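\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\dimtrg}{\operatorname{dim.trg}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}
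\title[Dimension theory and Sard's theorem]{Dimension theory and Sard's theorem for spaces of sections over the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fargues and Scholze attach a diamond of sections $\MM_Z$ to a quasi-projective scheme $Z$ over the Fargues--Fontaine curve of a $p$-adic field. Their Jacobian criterion describes $\MM_Z$ near the sections along which $Z$ is smooth and has a tangent bundle of positive slopes. We study $\MM_Z$ without either assumption.

We show that the Krull dimension of $\MM_Z$, its transcendence dimension and half of its cohomological dimension are equal. We also prove the formula for the dimension of fibres, and Sard's theorem, for all maps $\MM_Z\to\MM_W$ induced by morphisms of schemes. These results rest on a form of generic smoothness: every section satisfies the Jacobian criterion on a resolution of its own Zariski closure.
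\end{abstract}
\maketitle

\section*{Contents}
{\small
\begin{trivlist}
\item Introduction
\item 1. Reminders and notation
\item 2. Closed subfields of $F'$
\item 3. The sheaf $\Omega_{X'/X}$
\item 4. The invariant $\delta(K)$
\item 5. Application to the diamonds $\MM_Z$
\item Index of notation
\item References
\end{trivlist}}

\section*{Introduction}

\subsection{Generalities and notation}
Fix a finite extension $E$ of $\mathbf{Q}_p$ with residue field $\mathbf{F}_q$, a prime $\ell\neq p$, and a complete algebraically closed nonarchimedean field $C$ over $\mathbf{F}_q$. Let $X=X_C$ be the schematic Fargues--Fontaine curve \cite{FF} and let $F=F_C$ be its function field. The letters $C'$, $C_1$, \dots\ denote complete algebraically closed extensions of $C$, and we put $X'=X_{C'}$ and $F'=F_{C'}$.

If $Z$ is a quasi-projective $X$-scheme, its sections form a locally spatial diamond $\MM_Z$ over $C$, whose $C'$-points are the $X$-morphisms $s:X'\to Z$. Examples include Banach--Colmez spaces of sections of vector bundles, the zero loci of weighted homogeneous polynomials in them, and spaces of subbundles or of parabolic reductions of a given bundle. Let $T_s$ be the vector bundle on $X'$ dual to $s^*\Omega_{Z/X}$. The space $H^0(X',T_s)$ serves as the tangent space at $s$.

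When $Z$ is smooth, let $\MM_Z^{\sm}$ be the open locus where all the slopes of $T_s$ are positive. The Jacobian criterion of Fargues and Scholze \cite{FS} says that $\MM_Z^{\sm}$ is cohomologically smooth, of dimension $\deg T_s$ at $s$. It was applied to Rapoport--Zink spaces by Ivanov and Weinstein \cite{IW} and extended to stacks by Hamann \cite{Ham}. Howe \cite{Ho} has developed a general theory of such tangent spaces, with a view to a differential topology of diamonds.

Two difficulties remain. First, $\MM_Z^{\sm}$ may be empty, and the classical proofs of generic smoothness and of Sard's theorem do not apply, since perfectoid rings have no continuous derivations. Second, there is no satisfactory dimension theory for diamonds. They have several notions of dimension \cite[\S 21]{Sc}, which disagree in general, and topological transcendence degree is not additive in towers \cite{KT,Te2}. We resolve both difficulties for the diamonds $\MM_Z$.

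\subsection{The dimension of $\MM_Z$}
Let $U$ be an open subspace of $\MM_Z$. We consider three invariants.
\begin{enumerate}
\item The Krull dimension $\dim U$. This is the one used in dimension counts such as those of \cite{BFH}.
\item The transcendence dimension $\dimtrg U=\sup_s\tau(s)$. Here $\tau(s)$ is the least $n$ such that the point $s$ can be defined over the completed algebraic closure of a field $C(z_1,\dots,z_n)$.
\item The cohomological dimension $\cd_\ell U$, the supremum of the $i$ such that $H^i_c(U,\cF)\neq0$ for some \'etale $\mathbf{F}_\ell$-sheaf $\cF$.
\end{enumerate}
For general diamonds one only has $\dim\leq\dimtrg$ and $\cd_\ell\leq2\dimtrg$. A point of type $4$ of the disc, for instance, has $\dim=0$ and $\dimtrg=1$.

\begin{theorem}\label{introdim}
Let $Z$ be any quasi-projective $X$-scheme, and let $U$ be a nonempty partially proper open subspace of $\MM_Z$, for example $\MM_Z$ itself. Then
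\[ \dim U=\dimtrg U=\tfrac12\cd_\ell U. \]
In particular $\cd_\ell U$ does not depend on $\ell$.
\end{theorem}

The common value has an algebraic expression in terms of degrees of bundles of differentials (theorem \ref{dim}). It also behaves well in families. If $g:Z\to W$ is a morphism and $w\in\MM_W(C_1)$, the fibre of $\MM_Z\to\MM_W$ at $w$ is the diamond $\MM_{Z_w}$ over $C_1$, where $Z_w=Z\times_WX_{C_1}$.

\begin{theorem}\label{introfib}
For every morphism $g:Z\to W$ of quasi-projective $X$-schemes,
\[ \dim\MM_Z=\sup_w\bigl(\tau(w)+\dim\MM_{Z_w}\bigr), \]
where $w$ runs through the geometric points of $\MM_W$ with nonempty fibre.
\end{theorem}

\subsection{Sard's theorem}
Suppose that $W$ is smooth. A point of $\MM_W^{\sm}$ is a \emph{critical value} of $g$ if it is the image of some $s\in\MM_Z(C')$ such that
\[ dg:H^0(X',T_s)\longrightarrow H^0(X',T_{g\circ s}) \]
is not surjective.

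\begin{theorem}\label{introsard}
Every critical value $w\in\MM_W^{\sm}$ satisfies $\tau(w)<\deg T_w$. Consequently, every nonempty partially proper open subspace of $\MM_W^{\sm}$ contains a point of rank one which is not a critical value.
\end{theorem}

\subsection{Generic smoothness}
The three theorems above are deduced from the next one and from the constructions used to prove it. Its second part is analogous to the fact that, in characteristic $0$, a rational curve through two very general points of a variety is very free \cite[II.3]{Ko}.

\begin{theorem}\label{introgen}
We have $H^0(X',\Omega_{X'/X})=0$. Consequently, if $s:X'\to Z$ is any section, there is a smooth quasi-projective $X$-scheme $W$, with a birational morphism to the Zariski closure of $s(X')$, such that $s$ lifts to a point of $\MM_W^{\sm}$.
\end{theorem}

The proof has an algebraic half and an analytic half. In the algebraic half, we show that a nonzero global differential would produce a nontrivial finitely generated extension $K/F$ inside $F'$ whose differentials have only slopes $\geq0$. We use two classical ideas from the theory of foliations. Slope inequalities force integrability, as in Miyaoka's work \cite{Mi}. Positive leaves are algebraic, by the counting argument of Hartshorne, Bost and Bogomolov--McQuillan \cite{Har,Bo,BM}; see also \cite{CP}. The additional difficulty here is that the Harder--Narasimhan filtration of the differentials of a subfield need not be defined over that subfield.

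In the analytic half, we show that such a field $K$ has only a compact family of small deformations, and that moving the underlying perfectoid field produces too many. Replacing a missing derivation by field maps close to the identity is a familiar device in $p$-adic Hodge theory, where it gives Sen's operator \cite{Se} and Berger's connection \cite{Be}. We linearize in ordinary $E$-Banach spaces, a point of view on Banach--Colmez spaces which is also taken in \cite{HL}. The passage from differentials to a bound on transcendence degree is in the style of Ax \cite{Ax}, and proposition \ref{strong} imitates Hrushovski's self-sufficient closure \cite{Hr}.

Our results concern only diamonds of the form $\MM_Z$ and maps of algebraic origin, and the proofs need $E$ to have characteristic $0$. We do not claim that $\MM_Z$ has a dense cohomologically smooth open subspace. This already fails for $Z=\mathbf{A}^1_X$, where $\MM_Z$ is the locally profinite set $E$.

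\subsection{Plan of the article}
Chapter 1 states the results that we quote. Chapters 2 and 3 contain the algebraic and the analytic halves of the argument. In chapter 4 we attach an integer $\delta(K)$ to every finitely generated extension $K/F$ inside $F'$, and chapter 5 gives the applications to $\MM_Z$.

Theorem \ref{introdim} is part of theorem \ref{dim}. Theorems \ref{introfib} and \ref{introsard} are proved in paragraph \ref{secfib}. Theorem \ref{introgen} combines theorem \ref{vanish} and proposition \ref{gensm}.

\section{Reminders and notation}
Apart from two elementary lemmas, the material of this chapter is taken from \cite{FF,FS,Sc}.

\subsection{The curve $X$}\label{curve}
Let $\varpi$ be a uniformizer of $E$, and let $B$ be the period ring attached to $(E,C)$ in \cite{FF}. Put $P_d=B^{\varphi=\varpi^d}$ and $P=\bigoplus_{d\geq0}P_d$, so that $X=\operatorname{Proj}P$. We write $P'$ for the ring attached to $C'$. We use the following facts; see \cite[chapters 4, 6 and 8]{FF} and \cite[II.2]{FS}.
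\begin{enumerate}
\item[(a)] The scheme $X$ is integral, noetherian and regular of dimension $1$. We have $P_d=H^0(X,\OO(d))$ and $P_0=E$. A nonzero $t\in P_1$ has a single zero, which is simple, and this identifies the closed points of $X$ with $(P_1\setminus\{0\})/E^\times$. For $d\geq1$, every nonzero element of $P_d$ is a product of elements of $P_1$.
\item[(b)] Every vector bundle is a direct sum of the stable bundles $\OO(\lambda)$, $\lambda\in\mathbf{Q}$, and $\OO(\lambda)\otimes\OO(\mu)$ is a sum of copies of $\OO(\lambda+\mu)$. We have $H^0(\OO(\lambda))=0$ if and only if $\lambda<0$, and $H^1(\OO(\lambda))=0$ if $\lambda\geq0$.
\item[(c)] The $P_d$ are $E$-Banach spaces and multiplication is continuous. The map
\[ \mathfrak{l}:z\mapsto\sum_{n\in\mathbf{Z}}\varpi^{-n}[z^{q^n}] \]
is a homeomorphism from the maximal ideal $\mathfrak{m}_C$ of $\OO_C$ onto $P_1$.
\item[(d)] A morphism $\bigoplus_i\OO(a_i)\to\bigoplus_j\OO(b_j)$, with $a_i,b_j\geq0$, induces a map with closed image on global sections. Indeed, this map comes from a morphism of Banach--Colmez spaces, and these form an abelian category with an exact functor to Banach spaces \cite{Co}, \cite[\S8.4]{FF}.
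\item[(e)] An isometric embedding $C\to C'$ over $\mathbf{F}_q$ induces an injection $P\to P'$, compatible with $\mathfrak{l}$.
\end{enumerate}
It follows that $X'\to X$ is surjective. Above a closed point of $X$ there is exactly one point of $X'$, with ramification index $1$. The zero of an element of $P'_1\setminus P_1$ lies above the generic point of $X$.

\subsection{Nonnegative sheaves and negative sheaves}
From now on a \emph{sheaf} is a torsion-free quasi-coherent module over $\OO=\OO_{X'}$. Such a sheaf $M$ is flat, and is the filtered union of the vector bundles that it contains. Its generic fibre is written $M_{F'}$. A subsheaf is \emph{saturated} if the quotient is torsion-free.

We say that $M$ is \emph{nonnegative} if it is a filtered union of vector bundles with slopes $\geq0$. We say that $M$ is \emph{negative} if $H^0(X',M)=0$. By (b), the latter means that every vector bundle contained in $M$ has slopes $<0$.

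\begin{lemma}\label{sheaves}\leavevmode
\begin{enumerate}
\item If $M$ is nonnegative and $M\to M'$ is generically surjective, then $M'$ is nonnegative. An extension of nonnegative sheaves is nonnegative. A map from a nonnegative sheaf to a negative one is zero.
\item Every sheaf $M$ has a largest nonnegative subsheaf $M^+$. It is saturated, it contains the global sections of $M$, and $M/M^+$ is negative. The formation of $M^+$ commutes with filtered unions.
\item A negative sheaf of finite rank is a vector bundle. If $Q$ is negative, so is $\bigwedge^2Q$. If $Q$ is a negative bundle and $M$ is nonnegative, then $Q^\vee\otimes M$ is nonnegative.
\item If $M$ is nonnegative, then $M_{F'}$ is spanned by global sections of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
A bundle has slopes $\geq0$ if and only if all its quotient bundles have degree $\geq0$. This gives the first two assertions of (1) for bundles, and the first one in general by passing to unions. Let $0\to M'\to M\to M''\to0$ be exact with $M'$ and $M''$ nonnegative. Any bundle in $M$ lies in a bundle $N_1$ whose image in $M''$ is nonnegative, and $N_1\cap M'$ lies in a nonnegative bundle $N_2\subset M'$. The bundle $N_1+N_2$ is then an extension of nonnegative bundles. The last assertion of (1) follows from (b).

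For (2), take for $M^+$ the sum of all nonnegative bundles in $M$, and apply (1).

In a negative sheaf of finite rank, a strictly increasing chain of bundles of full rank has strictly increasing negative degrees, so it is finite. The rest of (3) follows from (b).

For (4) we may assume that $M$ is a bundle. The saturation $N$ of the subsheaf generated by $H^0(M)$ is nonnegative, so $H^1(N)=0$ and $H^0(M/N)=0$. As $M/N$ is also nonnegative, it is zero.
\end{proof}

\begin{lemma}\label{degree}
Let $u:M\to M'$ be a generically surjective map of vector bundles. If the slopes of $M$ are $\leq0$, then $\deg M'\geq\deg M$. If they are $<0$, equality holds only if $u$ is an isomorphism.
\end{lemma}

\begin{proof}
We have $\deg M'=\deg M-\deg(\ker u)+\operatorname{length}(\operatorname{coker}u)$.
\end{proof}

\subsection{The diamonds $\MM_Z$}
Let $Z$ be a quasi-projective $X$-scheme. The functor $\MM_Z$ sends an affinoid perfectoid space $S$ over $C$ to $\Hom_X(X_S,Z)$. It is locally closed in some $\MM_{\mathbf{P}^n_X}$. It is a locally spatial diamond, partially proper over $\Spa C$ and locally of finite transcendence dimension. If $Y\subset Z$ is closed, then $\MM_Y$ is closed in $\MM_Z$. The degree of the pull-back of a vector bundle on $Z$ is a locally constant function on $\MM_Z$. For all this see \cite[IV.4]{FS}. An open subspace of $\MM_Z$ is partially proper when it is stable under specialization.

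\begin{theorem}[{\cite[Theorem IV.4.2]{FS}}]\label{jacobian}
If $W$ is smooth and quasi-projective over $X$, then $\MM_W^{\sm}$ is open in $\MM_W$, and is $\ell$-cohomologically smooth over $\Spa C$, of dimension $\deg T_w$ at $w$.
\end{theorem}

A section $s\in\MM_Z(C')$ determines a rank one point of $\MM_Z$. The integer $\tau(s)$ is the least $n$ such that this point comes from a section over a field $C_1$ in which the algebraic closure of some $C(z_1,\dots,z_n)$ is dense. This is the modified topological transcendence degree of \cite[\S21]{Sc}, so our $\dimtrg$ is the one defined there.

\begin{theorem}[{\cite[\S\S21--22]{Sc}}]\label{bounds}
Let $Y$ be a locally spatial diamond over $\Spa C$ and let $\cF$ be an \'etale $\mathbf{F}_\ell$-sheaf on $Y$.
\begin{enumerate}
\item We have $\dim Y\leq\dimtrg Y$.
\item If $Y$ is spatial, then $H^i(Y,\cF)=0$ for $i>\dim Y+\dimtrg Y$.
\item If $f:Y\to Y'$ is a compactifiable map of locally spatial diamonds with $\dimtrg f<\infty$, then $R^if_!\cF=0$ for $i>2\dimtrg f$.
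\end{enumerate}
\end{theorem}

For $s\in\MM_Z(C')$, let $K_s\subset F'$ be the residue field of $Z$ at the image of the generic point of $X'$. It is finitely generated over $F$. If $C\subset C_1\subset C'$ and $K_s\subset F_{C_1}$, then $s$ is defined over $C_1$. Indeed, the $F_{C_1}$-point of $Z$ extends to a morphism from $X_{C_1}$ to a projective closure of $Z$, and this morphism lands in $Z$ because $X'\to X_{C_1}$ is surjective.

\section{Closed subfields of $F'$}
In this chapter we determine the nonnegative part of the sheaf of differentials of $X'$ over an arbitrary subfield of $F'$. All fields are subfields of $F'$. Of the facts in paragraph \ref{curve}, only (a) and (b) are used.

\subsection{The sheaves $\Omega_k$ and rigid extensions}
For a field $k$, let $\Omega_k$ be the $\OO$-submodule of the constant sheaf $\Omega_{F'/k}$ generated by $d\OO$. If $k\subset K$, the map $\Omega_k\to\Omega_K$ is surjective, and we put
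\[ \Omega(K/k)=\ker(\Omega_k\to\Omega_K). \]
As we are in characteristic $0$, this is the saturated subsheaf of $\Omega_k$ with generic fibre $\Omega_{K/k}\otimes_KF'$. Its rank is $\trdeg(K/k)$, but it need not be coherent a priori, even when that rank is finite. Its formation commutes with filtered unions in $K$. For $k\subset K\subset L$ there is an exact sequence
\begin{equation}\label{tower}
0\to\Omega(K/k)\to\Omega(L/k)\to\Omega(L/K)\to0.
\end{equation}

\begin{definition}
An extension $K/k$ is \emph{rigid} if it is finitely generated and $\Omega(K/k)$ is nonnegative. A field is \emph{closed} if it has no nontrivial rigid extension. We let $k^{\cl}$ be the union of the rigid extensions of $k$.
\end{definition}

Finite extensions are rigid, so a closed field is algebraically closed in $F'$. The goal of the chapter is the following result.

\begin{theorem}\label{closure}
If $k$ is closed, then $\Omega_k$ is negative. For every $k$ we have $\Omega_k^+=\Omega(k^{\cl}/k)$.
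\end{theorem}

\begin{lemma}\label{rigid}\leavevmode
\begin{enumerate}
\item If $K/k$ and $L/K$ are rigid, so is $L/k$. If $K/k$ is rigid and $k\subset L$, then $KL/L$ is rigid.
\item The rigid extensions of $k$ form a filtered family, and $k^{\cl}$ is the smallest closed field containing $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from lemma \ref{sheaves}(1), applied to \eqref{tower} and to the generically surjective map $\Omega(K/k)\to\Omega(KL/L)$. It shows that the family is filtered, and that a closed field containing $k$ contains $k^{\cl}$.

Let $K=k^{\cl}(g)$ be a rigid extension of $k^{\cl}$, where $g$ is a finite tuple. For all sufficiently large rigid extensions $k_1/k$ we have $\trdeg(k_1(g)/k_1)=\trdeg(K/k^{\cl})$. The sheaves $\Omega(k_1(g)/k_1)$ are then subsheaves of full rank of $\Omega(K/k^{\cl})$, and by \eqref{tower} their union is the whole of it. One of them therefore contains a nonnegative bundle of full rank, and so is nonnegative. For this $k_1$ the extension $k_1(g)/k$ is rigid. Hence $K=k^{\cl}$.
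\end{proof}

\subsection{Integrability}
In this paragraph and the next, $L$ is a closed field containing $k$, and $\cN=\Omega(L/k)^+$. This is a saturated subsheaf of $\Omega_k$.

The exterior derivative maps $\Omega_k$ to $\bigwedge^2\Omega_k$, since $\Omega_k$ consists locally of sums of forms $a\,db$ with $a,b\in\OO$. For every saturated $N\subset\Omega_k$ it induces an $\OO$-linear map
\[ \kappa_N:N\longrightarrow\textstyle\bigwedge^2(\Omega_k/N). \]

\begin{lemma}\label{rational}
The vector space $\cN_{F'}$ is spanned by elements of $\Omega_{L/k}$.
\end{lemma}

\begin{proof}
The sheaf $\cN$ is the union of the sheaves $N=\Omega(K/k)^+$, for $K\subset L$ finitely generated over $k$, so it suffices to treat one such $N$. The sheaf $Q=\Omega(K/k)/N$ is a negative bundle. After reordering a transcendence basis $g_1,\dots,g_n$ of $K/k$, we find a basis of $N_{F'}$ of the form
\[ \omega_a=dg_a+\sum_{b>r}c_{ab}\,dg_b\qquad(1\leq a\leq r), \]
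with $c_{ab}\in F'$. The $dg_b$ with $b>r$ give a basis of $Q_{F'}$.

The sheaf $\bigwedge^2(\Omega_k/N)$ has a filtration with torsion-free graded pieces $\bigwedge^2Q$, $Q\otimes\Omega_K$ and $\bigwedge^2\Omega_K$. Since $d\omega_a=\sum_bdc_{ab}\wedge dg_b$, the component of $\kappa_N$ in the last piece vanishes. We obtain a map $N\to Q\otimes\Omega_K$, which sends $\omega_a$ to $-\sum_bdg_b\otimes dc_{ab}$.

The associated map $Q^\vee\otimes N\to\Omega_K$ has a nonnegative source, and its generic image is spanned by the $dc_{ab}$. Hence the extension of $K$ generated by the $c_{ab}$ is rigid. As $L$ is closed, the $c_{ab}$ belong to $L$.
\end{proof}

\begin{corollary}\label{integrable}
We have $\kappa_\cN=0$. The space $\cD$ of $k$-derivations of $F'$ which vanish on $\cN_{F'}$ is stable under the Lie bracket.
\end{corollary}

\begin{proof}
By lemma \ref{rational}, the map $\kappa_\cN$ takes its values generically in $\bigwedge^2(\Omega(L/k)/\cN)$. This subsheaf is saturated, so it contains the image of $\kappa_\cN$. It is also negative, so $\kappa_\cN=0$. For $\omega\in\cN_{F'}$ and $\partial,\partial'\in\cD$, Cartan's formula now gives $\omega([\partial,\partial'])=-d\omega(\partial,\partial')=0$.
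\end{proof}

\subsection{Algebraicity of the leaves}
Let $L_0=\{g\in F':dg\in\cN_{F'}\}$ be the field of constants of $\cD$. It contains $k$ and is algebraically closed in $F'$. Its elements are algebraic over $L$, so $L_0\subset L$.

\begin{proposition}\label{leaves}
We have $\cN=\Omega(L_0/k)$, and the field $L_0$ is closed.
\end{proposition}

Fix $K\subset L$ finitely generated over $k$. Let $Q$ be the saturated subsheaf of $\Omega_k/\cN$ generically spanned by $dK$, and let $\rho$ be its rank. It is contained in $\Omega(L/k)/\cN$, so it is a negative bundle.

\begin{lemma}\label{count}
We have $\trdeg(KL_0/L_0)\leq\rho$.
\end{lemma}

\begin{proof}
If $\rho=0$, then $K\subset L_0$. Suppose that $\rho\geq1$. The slopes of $Q$ are negative with denominators at most $\rho$, so they are $\leq-1/\rho$. Those of $\Sym^jQ$ are therefore $\leq-j/\rho$.

Let $g_1,\dots,g_e\in K$ be algebraically independent over $L_0$, and let $D\neq0$ be an effective divisor which bounds their poles. For $m\geq1$, let $h_1,\dots,h_r$ be the monomials of degree $\leq m$ in the $g_i$, so that $r=\binom{m+e}{e}$. Define saturated subsheaves $\OO^r=M_0\supset M_1\supset\cdots$ by
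\[ M_j=\Bigl\{\lambda:\ \sum_i\lambda_i\,\partial_1\cdots\partial_l(h_i)=0\text{ for all }0\leq l<j\text{ and }\partial_1,\dots,\partial_l\in\cD\Bigr\}. \]

We first show that $M_j=0$ for $j$ large. The space $\bigcap_j(M_j)_{F'}$ is stable under the coordinatewise action of $\cD$, as one sees by differentiating its equations. Its reduced echelon basis therefore has entries in $L_0$. A vector of this basis would be a linear relation between the $h_i$ over $L_0$, so the space is zero.

Next we construct an injection
\begin{equation}\label{symbol}
M_j/M_{j+1}\hookrightarrow(\Sym^jQ)(mD).
\end{equation}
For a local section $\lambda$ of $M_j$, put $b_\lambda(\partial_1,\dots,\partial_j)=\sum_i\lambda_i\,\partial_1\cdots\partial_j(h_i)$. By corollary \ref{integrable} and the Leibniz rule, permuting the $\partial_l$, or moving a scalar to the left, changes $\partial_1\cdots\partial_j$ by a combination of shorter products. Hence $b_\lambda$ is symmetric and $F'$-multilinear. It vanishes if $\partial_j$ kills $K$, so it is an element of $\Sym^jQ_{F'}$. It is zero exactly when $\lambda\in M_{j+1}$.

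To bound its poles, let $x$ be a closed point, let $u$ be a local equation of $mD$ at $x$, and let $\lambda\in M_{j,x}$. We have $uh_i\in\OO_x$, and the Leibniz rule gives
\[ u\,b_\lambda(\partial_1,\dots,\partial_j)=\sum_i\lambda_i\,\partial_1\cdots\partial_j(uh_i). \]
If $S\subset\OO_x$ is finite, then $Q_x$ is saturated in the finitely generated submodule $Q_x+\OO_x\,dS$ of $(\Omega_k/\cN)_x$, so it is a direct summand. Every linear form $Q_x\to\OO_x$ is therefore induced by some $\partial\in\cD$ with $\partial(S)\subset\OO_x$. Given $j$ such linear forms, we can thus choose successively $\partial_j,\partial_{j-1},\dots,\partial_1$ inducing them, in such a way that all the $\partial_l\cdots\partial_j(uh_i)$ lie in $\OO_x$. This shows that $ub_\lambda\in\Sym^jQ_x$, and proves \eqref{symbol}.

Let $r_j$ be the rank of $M_j/M_{j+1}$. By \eqref{symbol} we have $r_j\leq\binom{j+\rho-1}{\rho-1}$ and
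\[ 0=\deg\OO^r\leq\sum_jr_j\,(m\deg D-j/\rho). \]
Hence $\sum_jjr_j\leq r\rho m\deg D$. The indices $j>2\rho m\deg D$ therefore account for at most half of $r=\sum_jr_j$, and
\[ \frac12\binom{m+e}{e}\leq\binom{2\rho m\deg D+\rho}{\rho}. \]
Letting $m$ tend to infinity gives $e\leq\rho$.
\end{proof}

\begin{proof}[Proof of proposition \ref{leaves}]
The inclusion $\Omega(L_0/k)\subset\cN$ is clear. For $K$ as above, the span of $dK$ in $\Omega_{F'/L_0}$ has dimension at most $\rho$, and it maps onto $Q_{F'}$. This map is therefore bijective. So an element of $\cN_{F'}$ which lies in the span of $dK$ vanishes in $\Omega_{F'/L_0}$. As $K$ is arbitrary, $\cN=\Omega(L_0/k)$.

A rigid extension $K_1$ of $L_0$ is contained in the closed field $L$. The nonnegative sheaf $\Omega(K_1/L_0)$ then embeds in $\Omega(L/L_0)=\Omega(L/k)/\cN$, which is negative. Hence $K_1/L_0$ is algebraic, and $K_1=L_0$.
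\end{proof}

\subsection{Descent to a finitely generated field}
To conclude, we apply proposition \ref{leaves} to a field which is as small as possible for a given differential form.

\begin{proof}[Proof of theorem \ref{closure}]
The sheaf $\Omega(k^{\cl}/k)$ is nonnegative, and the quotient of $\Omega_k$ by it is $\Omega_{k^{\cl}}$. So the second assertion follows from the first.

Let $k$ be closed and let $\omega\in H^0(X',\Omega_k)$. Write $\omega=\sum_{i=1}^na_i\,dg_i$ with $a_i,g_i\in F'$. Consider the closed fields $L\supset k$ such that $\omega$ is a section of $\Omega(L/k)$; the field $F'$ is one of them. Choose one for which $\trdeg(L(g)/L)$ is maximal.

Let $\mathfrak{p}\subset L[Y_1,\dots,Y_n]$ be the ideal of relations of $g$. Let $K$ be the smallest subfield of $L$ containing $k$ over which $\mathfrak{p}$ is defined. It is finitely generated over $k$, and $\trdeg(K(g)/K)=\trdeg(L(g)/L)$. The $dg_i$ therefore satisfy the same linear relations in $\Omega_{F'/K}$ and in $\Omega_{F'/L}$, so $\omega$ is a section of $\Omega(K/k)$.

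Apply proposition \ref{leaves} to the closed field $K^{\cl}\subset L$. It gives a closed field $L_0\subset K^{\cl}$ with $\Omega(L_0/k)=\Omega(K^{\cl}/k)^+$. This sheaf contains $\omega$. By maximality, $\trdeg(L_0(g)/L_0)=\trdeg(L(g)/L)$. Since $L_0$ is algebraically closed in $F'$, the ideal of relations of $g$ over $L_0$ generates a prime ideal of $L[Y]$. This ideal is contained in $\mathfrak{p}$ and has the same dimension, so it equals $\mathfrak{p}$. Hence $K\subset L_0$, which means that
\[ \Omega(K/k)\subset\Omega(K^{\cl}/k)^+. \]
The right side is the filtered union of the saturated subsheaves $\Omega(K_1/k)^+$, for $K_1/K$ rigid. As the left side has finite rank, it is contained in one of them. For this $K_1$, the negative sheaf $\Omega(K_1/k)/\Omega(K_1/k)^+$ is a quotient of the nonnegative sheaf $\Omega(K_1/K)$, so it is zero. Thus $K_1/k$ is rigid. As $k$ is closed, $K=K_1=k$ and $\omega=0$.
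\end{proof}

\section{The sheaf $\Omega_{X'/X}$}
This chapter contains the analytic part of the argument. By paragraph \ref{curve}, the maps of local rings induced by $X'\to X$ are flat with regular fibres. They are regular homomorphisms, since all residue fields have characteristic $0$. By N\'eron--Popescu desingularization \cite[Tag 07GC]{St}, the module $\Omega_{X'/X}$ is flat, and so it is equal to $\Omega_F$.

\begin{theorem}\label{vanish}
The field $F$ is closed in $F'$. Hence $H^0(X',\Omega_{X'/X})=0$.
\end{theorem}

The second assertion follows from the first by theorem \ref{closure}. We need three lemmas.

\subsection{Logarithmic generators}
The sheaf $\Omega(K/F)$ was defined by saturation. We first describe it by generators.

\begin{lemma}\label{log}
Let $F\subset K\subset F'$, and let $x$ be a closed point of $X'$, with uniformizer $\pi$. The module $\Omega(K/F)_x$ is generated by the forms $\dlog g$ with $g\in K\cap\OO_x^\times$, and the forms $\pi\dlog g$ with $g\in K^\times$.
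\end{lemma}

\begin{proof}
These forms clearly belong to $\Omega(K/F)_x$. Put $A=\OO_x$ and $A_1=A\cap K$, and let $A_0$ be the local ring of $X$ at the image of $x$. Let $\kappa\supset\kappa_1\supset\kappa_0$ be the residue fields. We use the following remark: a map from an $A$-module to a torsion-free $A$-module, which is injective modulo $\pi$, has saturated image.

Suppose first that $x$ lies above a closed point of $X$, or that $A_1=K$. Then the maximal ideal of $A_0$ generates that of $A_1$, so
\[ \Omega_{A_1/A_0}\otimes_{A_1}\kappa=\Omega_{\kappa_1/\kappa_0}\otimes_{\kappa_1}\kappa. \]
This space injects into the quotient $\Omega_{\kappa/\kappa_0}$ of $\Omega_{A/A_0}\otimes\kappa$. By the remark, $\Omega(K/F)_x$ is generated by $dA_1$. For $a\in A_1$, one of $a$ and $1+a$ is a unit, and the lemma follows.

In the remaining case $A_0=F$, and $A_1$ is a discrete valuation ring. Write its uniformizer as $\pi_1=u\pi^e$, with $u\in A^\times$ and $e\geq1$. Put
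\[ \Omega^{\log}_A=(\Omega_{A/F}\oplus A\dlog\pi)/(d\pi-\pi\dlog\pi), \]
and define $\Omega^{\log}_{A_1}$ in the same way. In characteristic $0$ the conormal sequence is exact on the left, so $d\pi\notin\pi\Omega_{A/F}$. Hence $\Omega^{\log}_A$ is torsion-free. We have
\[ \Omega^{\log}_A\otimes\kappa=\Omega_{\kappa/F}\oplus\kappa\dlog\pi, \]
and likewise for $A_1$. The map $\Omega^{\log}_{A_1}\otimes A\to\Omega^{\log}_A$ sends $\dlog\pi_1$ to $e\dlog\pi+\dlog u$, so it is injective modulo $\pi$. By the remark, an element of $\Omega(K/F)_x$ has the form $\eta+a\dlog\pi_1$, with $\eta\in A\,dA_1$ and $a\in A$. As it belongs to $\Omega_{A/F}$, we have $a\in\pi A$.
\end{proof}

\subsection{Deformations of a tuple of periods}
Let $t=(t_1,\dots,t_n)\in(P'_1)^n$. Grade $P[Y_1,\dots,Y_n]$ by giving degree $1$ to the $Y_i$. Choose homogeneous elements $R_1,\dots,R_m$ of this ring, of degrees $d_1,\dots,d_m$, which generate the ideal of relations of $t$ over $\Frac P$. Put
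\[ \Sigma=\{t'\in(P'_1)^n:R_1(t')=\dots=R_m(t')=0\}, \]
and let $J:(P'_1)^n\to\bigoplus_jP'_{d_j}$ be the map $v\mapsto\bigl(\sum_i\frac{\partial R_j}{\partial Y_i}(t)\,v_i\bigr)_j$.

\begin{lemma}\label{compact}
If $\ker J$ is finite-dimensional over $E$, then $t$ has a compact neighbourhood in $\Sigma$.
\end{lemma}

\begin{proof}
Let $\mu$ be a continuous projection of $(P'_1)^n$ onto $\ker J$. The image of $J$ is closed by (d). By the open mapping theorem, there is a constant $c$ such that $\|v\|\leq c\max(\|\mu v\|,\|Jv\|)$ for all $v$.

If $t',t''\in\Sigma$ are at distance at most $\varepsilon\leq1$ from $t$, expanding $R_j(t')-R_j(t'')=0$ gives $\|J(t'-t'')\|\leq c'\varepsilon\|t'-t''\|$, with $c'$ independent of $\varepsilon$. For $\varepsilon$ small we deduce that
\[ \|t'-t''\|\leq c\,\|\mu t'-\mu t''\|. \]
Bounded subsets of $\ker J$ are precompact. The intersection of $\Sigma$ with the closed ball of radius $\varepsilon$ around $t$ is therefore precompact. It is also complete.
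\end{proof}

\begin{lemma}\label{move}
If $t$ has a compact neighbourhood in $\Sigma$, then $t\in P_1^n$.
\end{lemma}

\begin{proof}
Write $t_l=\mathfrak{l}(z_l)$ with $z_l\in\mathfrak{m}_{C'}$. Let $C_l\subset C'$ be the completed algebraic closure of $C(z_1,\dots,z_l)$, with $C_0=C$. Suppose that $C_n\neq C$, and let $i$ be the largest index such that $z_i\notin C_{i-1}$. Let $H$ be the completion of $C_{i-1}(z_i)$. Then $C_n$ is the completed algebraic closure of $H$.

Let $y\in C'$ be such that $|y|$ is smaller than the distance from $z_i$ to $C_{i-1}$. Then $|z_i+y-a|=|z_i-a|$ for all $a\in C_{i-1}$. As $C_{i-1}$ is algebraically closed, the rule $z_i\mapsto z_i+y$ defines an isometric $C_{i-1}$-embedding $\sigma_y:H\to C'$. When $y\to0$, the maps $\sigma_y$ converge pointwise to the inclusion. This is clear on $C_{i-1}(z_i)$, and it extends to $H$ because they are isometries.

Fix $\eta>0$. Choose a finite separable extension $H(a)\subset C_n$ of $H$, and elements $a_l\in H(a)$ with $|a_l-z_l|<\eta$ for $1\leq l\leq n$. Let $f$ be the minimal polynomial of $a$ over $H$. By continuity of roots, $\sigma_y(f)$ has a root $a_y\in C'$ which tends to $a$ when $y\to0$. Extend $\sigma_y$ to $H(a)$ by $a\mapsto a_y$, then in any way to the algebraic closure of $H$. As $H$ is complete, this extension is isometric, and so it extends to $C_n$. For all sufficiently small $y$ we have $|\sigma_y(a_l)-a_l|<\eta$, and hence $|\sigma_y(z_l)-z_l|<\eta$, for every $l$.

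By (e), the relations $R_j(t)=0$ hold in the graded ring attached to $C_n$, and $\sigma_y$ induces a $P$-algebra map from this ring to $P'$. Hence $(\mathfrak{l}(\sigma_yz_l))_l$ belongs to $\Sigma$. As $\eta$ was arbitrary, the image of any neighbourhood of $t$ in $\Sigma$ under the continuous map $t'\mapsto\mathfrak{l}^{-1}(t'_i)$ contains a disc of $C'$ around $z_i$. Since $C'$ is not locally compact, no such neighbourhood is compact.
\end{proof}

\begin{proof}[Proof of theorem \ref{vanish}]
Let $K/F$ be a rigid extension. By lemma \ref{sheaves}(4), there are global sections $\omega_1,\dots,\omega_r$ of $\Omega(K/F)$ which span its generic fibre. An expression of $\omega_j$ at a point $x$ by the generators of lemma \ref{log} remains valid on an open neighbourhood of $x$, on which the functions involved have no other zeros or poles. By quasi-compactness there is thus a finite set $G\subset K^\times$ with the following property. At every closed point $x$, we can write
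\begin{equation}\label{local}
\omega_j=\sum_{g\in G}a_g\dlog g,\qquad a_g\in\OO_x,\quad a_g(x)=0\text{ if }\operatorname{ord}_x(g)\neq0.
\end{equation}
We enlarge $G$ so that $K=F(G)$.

By (a), there are $t_1,\dots,t_n\in P'_1$, with pairwise distinct zeros, such that each $g\in G$ has the form $c\prod_it_i^{m_i}$, with $c\in E^\times$ and $\sum_im_i=0$. We may assume that each $t_i$ occurs in some $g$. We claim that $\ker J$ is finite-dimensional for this tuple $t$.

An element $v\in\ker J$ defines a $\Frac P$-derivation $\partial_v:(\Frac P)(t)\to\Frac P'$ with $\partial_v(t_i)=v_i$. For $g\in G$ we have
\[ \partial_v(g)/g=\sum_im_iv_i/t_i. \]
This is an element of $F'$, with at most simple poles, located at the zeros and poles of $g$. In particular $\partial_v$ restricts to an $F$-derivation $K\to F'$. By \eqref{local}, the functions $\omega_j(\partial_v)$ have no poles, so they belong to $E$.

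We obtain an $E$-linear map $\ker J\to E^r$. If $v$ is in its kernel, then $\partial_v$ kills $K$, so $\sum_im_iv_i/t_i=0$ for every $g\in G$. Each $v_i$ then vanishes at the zero of $t_i$, which means that $v_i\in Et_i$. Hence $\dim_E\ker J\leq r+n$, as claimed.

Lemmas \ref{compact} and \ref{move} now give $t\in P_1^n$. Thus $G\subset F$ and $K=F$.
\end{proof}

\section{The invariant $\delta(K)$}
In this chapter $K$ and $L$ are finitely generated extensions of $F$ inside $F'$. By theorem \ref{vanish} and lemma \ref{sheaves}(3), the sheaf $\Omega(K/F)$ is a vector bundle with slopes $<0$. We put
\[ \delta(K)=\delta(K/F)=-\deg\Omega(K/F). \]
This is an integer $\geq0$, which vanishes only if $K=F$. If $K\subset L$, then \eqref{tower} shows that $\Omega(L/K)$ is a vector bundle and that
\begin{equation}\label{add}
\delta(L)=\delta(K)-\deg\Omega(L/K).
\end{equation}
In particular $\delta(L)\leq\delta(K)$ if $L/K$ is rigid.

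\subsection{Fields of definition}
The integer $\delta(K)$ bounds the number of parameters needed to define $K$.

\begin{proposition}\label{param}
There are $z_1,\dots,z_n\in C'$, with $n\leq\delta(K)$, such that $K\subset F_{C_1}$, where $C_1$ is the completed algebraic closure of $C(z_1,\dots,z_n)$.
\end{proposition}

\begin{proof}
We argue by induction on $\delta(K)$, allowing $C$ to vary. If $\delta(K)=0$, then $K=F$. Otherwise choose $g\in K\setminus F$. In a factorization of $g$ into elements of $P'_1$ with distinct zeros, some factor $t=\mathfrak{l}(z)$ is not in $P_1$. Let $x$ be its zero, let $\pi$ be a uniformizer at $x$, and let $m=\operatorname{ord}_x(g)\neq0$. Let $C_2$ be the completed algebraic closure of $C(z)$, and put $F_2=F_{C_2}$. Consider the generically surjective map of bundles
\[ u:\Omega(K/F)\longrightarrow\Omega(KF_2/F_2). \]

The point $x$ lies above the generic point of $X$, so $d\pi\notin\pi\Omega_{F,x}$. As $\pi\dlog g\equiv m\,d\pi$ modulo $\pi\Omega_{F,x}$, the form $\pi\dlog g$ is nonzero in the fibre of $\Omega(K/F)$ at $x$. On the other hand $F_2$ contains a uniformizer at $x$, so $g$ is the product of an element of $F_2$ and a unit of $\OO_x$. Hence $\dlog g\in\Omega(KF_2/F_2)_x$, and $u(\pi\dlog g)$ vanishes in the fibre at $x$.

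Thus $u$ is not an isomorphism, and lemma \ref{degree} gives $\delta(KF_2/F_2)<\delta(K/F)$. We conclude by applying the induction hypothesis over $C_2$.
\end{proof}

\begin{corollary}\label{tau}
If $s\in\MM_Z(C')$ and $K_s\subset K$, then $\tau(s)\leq\delta(K)$.
\end{corollary}

\begin{proof}
The section $s$ is defined over the field $C_1$ of the proposition.
\end{proof}

\subsection{Minimal fields}
We say that $K$ is \emph{minimal} if $\delta(L)=\delta(K)$ for every rigid extension $L/K$.

\begin{proposition}\label{strong}
Every $K$ has a rigid extension which is minimal. If $K$ is minimal, then $\Omega(L/K)$ has slopes $\leq0$ for every $L\supset K$.
\end{proposition}

\begin{proof}
For the first assertion, take a rigid extension on which $\delta$ is as small as possible, and use lemma \ref{rigid}(1).

Suppose that $\Omega(L/K)$ contains a nonzero bundle $N$ with slopes $>0$. By theorem \ref{closure} we have $N\subset\Omega_K^+=\Omega(K^{\cl}/K)$. So $N\subset\Omega(K_1/K)$ for some rigid extension $K_1/K$. The slopes of $\Omega(K_1/K)$ are $\geq0$ and not all zero. By \eqref{add} we get $\delta(K_1)<\delta(K)$, and $K$ is not minimal.
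\end{proof}

\section{Application to the diamonds $\MM_Z$}
We can now prove the results stated in the introduction. For $s\in\MM_Z(C')$, the natural map $s^*\Omega_{Z/X}\to\Omega_{X'/X}$ induces a generically surjective map
\begin{equation}\label{cot}
s^*\Omega_{Z/X}\longrightarrow\Omega(K_s/F).
\end{equation}

\subsection{Generic smoothness}
Every section lies in the Jacobian locus of a smooth model of its Zariski closure.

\begin{proposition}\label{gensm}
Let $s\in\MM_Z(C')$, and let $Z_1\subset Z$ be the reduced Zariski closure of $s(X')$. There are a smooth quasi-projective $X$-scheme $W$, a birational morphism $W\to Z_1$, and a lift $w:X'\to W$ of $s$, such that $w\in\MM_W^{\sm}$ and $\deg T_w\geq\delta(K_s)$.
\end{proposition}

\begin{proof}
The scheme $X$ is a Dedekind scheme over $\mathbf{Q}$, so it is excellent. By resolution of singularities \cite{Te1}, there is a projective birational morphism $W_1\to Z_1$ with $W_1$ regular and integral. The generic point of $X'$ maps to that of $Z_1$, so $s$ lifts to $w:X'\to W_1$ by the valuative criterion of properness.

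Let $W$ be the smooth locus of the flat morphism $W_1\to X$. It contains the generic fibre. Let $x\in X'$ lie above a closed point of $X$, with uniformizer $\pi$. As $\pi$ is also a uniformizer at $x$, it does not lie in the square of the maximal ideal of $W_1$ at $w(x)$. The fibre of $W_1\to X$ is therefore regular at $w(x)$, hence smooth there. So $w$ factors through $W$.

The function field of $W$ is $K_s$, so the map $w^*\Omega_{W/X}\to\Omega(K_s/F)$ is injective and generically bijective. It follows that $w^*\Omega_{W/X}$ has slopes $<0$ and degree at most $-\delta(K_s)$.
\end{proof}

\subsection{Comparison of the three dimensions}
The aim of this paragraph is the following more precise form of theorem \ref{introdim}.

\begin{theorem}\label{dim}
If $U$ is a nonempty partially proper open subspace of $\MM_Z$, then
\[ \dim U=\dimtrg U=\tfrac12\cd_\ell U=\sup_s\delta(K_s), \]
where $s$ runs through $U(C')$ and $C'$ varies.
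\end{theorem}

We first treat the Jacobian locus.

\begin{lemma}\label{smoothdim}
Let $W$ be smooth, and let $V$ be a nonempty partially proper open subspace of $\MM_W^{\sm}$ on which $\deg T_w$ is equal to a constant $e$. Then $\delta(K_w)\leq e$ for every geometric point $w$ of $V$, and
\[ \dim V=\dimtrg V=\tfrac12\cd_\ell V=e. \]
\end{lemma}

\begin{proof}
The first assertion is lemma \ref{degree} applied to \eqref{cot}. By corollary \ref{tau} and theorem \ref{bounds}, it implies $\dim V\leq\dimtrg V\leq e$ and $\cd_\ell V\leq2e$.

By theorem \ref{jacobian}, the dualizing complex of $V$ is $\cL[2e]$, where $\cL$ is an $\mathbf{F}_\ell$-local system of rank one. For every nonempty open $Y\subset V$, the dual of $H^{2e}_c(Y,\cL)$ is $H^0(Y,\mathbf{F}_\ell)\neq0$. Taking $Y=V$ gives $\cd_\ell V=2e$.

Now take $Y$ quasi-compact. As $V$ is partially proper, the canonical compactification $j:Y\to\overline{Y}$ of $Y$ over $\Spa C$ is the closure of $Y$ in $V$. It is quasi-compact, and it is a closed subdiamond of $V$, so it is spatial. We have
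\[ H^{2e}(\overline{Y},j_!\cL)=H^{2e}_c(Y,\cL)\neq0. \]
Theorem \ref{bounds}(2) gives $2e\leq\dim\overline{Y}+\dimtrg\overline{Y}\leq\dim V+\dimtrg V$. Both terms are therefore equal to $e$.
\end{proof}

\begin{proof}[Proof of theorem \ref{dim}]
Put $d=\sup_s\delta(K_s)$. Corollary \ref{tau} and theorem \ref{bounds} give $\dim U\leq\dimtrg U\leq d$ and $\cd_\ell U\leq2d$.

Conversely, let $s\in U(C')$. Choose $W$ and $w$ as in proposition \ref{gensm}, and put $e=\deg T_w\geq\delta(K_s)$. Let $Y\subset W$ be a proper closed subset outside of which $W\to Z$ is an immersion. Let $V\subset\MM_W^{\sm}$ be the locus of sections which have a tangent bundle of degree $e$, do not factor through $Y$, and have their image in $U$. This is a partially proper open subspace, and it contains $w$.

A geometric point of $V$ is determined by its restriction to the generic point of the curve, and hence by its image in $U$. So the map $f:V\to U$ is injective. It sends strict chains of specializations to strict chains, and lemma \ref{smoothdim} gives $\dim U\geq\dim V=e$.

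A point of $V$ and its image in $U$ have the same associated field $K_s$, hence the same fields of definition, so $\dimtrg f=0$. The map $f$ is partially proper, hence compactifiable. By theorem \ref{bounds}(3) we have $Rf_!\cF=f_!\cF$ for every sheaf $\cF$ on $V$, so $H^i_c(U,f_!\cF)=H^i_c(V,\cF)$. Hence $\cd_\ell U\geq\cd_\ell V=2e$. Taking the supremum over $s$ finishes the proof.
\end{proof}

\subsection{Fibres and critical values}\label{secfib}
Let $g:Z\to W$ be a morphism of quasi-projective $X$-schemes. Both remaining theorems follow from proposition \ref{strong}.

\begin{proof}[Proof of theorem \ref{introfib}]
Consider a rank one point of $\MM_Z$. Represent its image in $\MM_W$ by a section $w$ over a field $C_1$ which is the completed algebraic closure of a field with $\tau(w)$ generators over $C$. The given point comes from a point of $\MM_{Z_w}$, which can be defined by adjoining at most $\dimtrg\MM_{Z_w}$ further elements to $C_1$. Together with theorem \ref{dim}, applied over $C$ and over $C_1$, this gives the inequality $\leq$.

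Conversely, let $w\in\MM_W(C_1)$ be arbitrary, put $F_1=F_{C_1}$, and let $s\in\MM_{Z_w}(C')$. We view $s$ also as a section of $Z$, so that $K_w\subset K_s$. Let $K$ be a rigid extension of $K_w$ which is minimal. Since $F_1$ is closed in $F'$ by theorem \ref{vanish}, and contains $K_w$, it contains $K$. The extension $KK_s/K_s$ is rigid, so \eqref{add} gives
\[ \delta(K_s)\geq\delta(KK_s)=\delta(K)-\deg\Omega(KK_s/K). \]
By corollary \ref{tau} we have $\delta(K)\geq\tau(w)$. By proposition \ref{strong}, the bundle $\Omega(KK_s/K)$ has slopes $\leq0$. It maps generically onto $\Omega(F_1K_s/F_1)$, so lemma \ref{degree} gives $-\deg\Omega(KK_s/K)\geq\delta(F_1K_s/F_1)$. Hence
\[ \dim\MM_Z\geq\delta(K_s)\geq\tau(w)+\delta(F_1K_s/F_1). \]
The field $F_1K_s$ is the one attached to $s$ as a section of $Z_w$. By theorem \ref{dim} over $C_1$, the supremum of the last term over $s$ is $\dim\MM_{Z_w}$.
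\end{proof}

\begin{proof}[Proof of theorem \ref{introsard}]
Let $s\in\MM_Z(C')$ be such that $w=g\circ s$ lies in $\MM_W^{\sm}$, and put $e=\deg T_w$. By corollary \ref{tau} and lemma \ref{smoothdim}, every rigid extension $K/K_w$ satisfies
\[ \tau(w)\leq\delta(K)\leq\delta(K_w)\leq e. \]
Suppose that $\tau(w)=e$. We must show that $dg$ is surjective at $s$. All the inequalities above are now equalities. Hence $K_w$ is minimal, and lemma \ref{degree} shows that $w^*\Omega_{W/X}\to\Omega(K_w/F)$ is an isomorphism. The dual of \eqref{tower} is then an exact sequence of vector bundles
\[ 0\to\Omega(K_s/K_w)^\vee\to\Omega(K_s/F)^\vee\to T_w\to0. \]
The left term has slopes $\geq0$ by proposition \ref{strong}, so its $H^1$ vanishes. The map
\[ H^0(X',\Omega(K_s/F)^\vee)\longrightarrow H^0(X',T_w) \]
is therefore surjective. By \eqref{cot} it factors through $dg:H^0(X',T_s)\to H^0(X',T_w)$, which is thus surjective too.

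Finally, by lemma \ref{smoothdim}, every nonempty partially proper open subspace of $\MM_W^{\sm}$ contains a rank one point with $\tau(w)=\deg T_w$. Such a point is not a critical value.
\end{proof}

\section*{Index of notation}
\noindent
$X$, $X'$, $F$, $F'$, $T_s$, $\MM_Z^{\sm}$: 0.1.\quad
$\dim$, $\dimtrg$, $\cd_\ell$, $Z_w$: 0.2.\quad
$P_d$, $\mathfrak{l}$: 1.1.\quad
$M^+$: 1.2.\quad
$\MM_Z$, $\tau(s)$, $K_s$: 1.3.\quad
$\Omega_k$, $\Omega(K/k)$, $k^{\cl}$: 2.1.\quad
$\delta(K)$: chapter 4.

\end{document}
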